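\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Deformation theory and fields of definition\\ of finite simple quotients of triangle groups}
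\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract}\quad
Larsen, Lubotzky and Marion showed that a hyperbolic triangle group usually has finite simple quotients $X(p^f)$ of a given Lie type with $f$ arbitrarily large. We prove that this abundance disappears over every number field $K$: if $p$ is odd and $X(p^f)$ is the Galois group of a regular extension of $K(t)$ with three branch points, then $f$ is bounded in terms of $X$ and $[K:\Q]$ alone. This follows from a non-abelian Katz--Lang theorem which is uniform in the coefficients. On a smooth variety over a number field, the number of irreducible $\overline{\F}_p$-local systems of given rank with Galois orbit of bounded size is bounded independently of the odd prime $p$.

\section{Introduction}

Consider the triangle group
$$T=T_{a,b,c}=\langle x,y,z: x^a=y^b=z^c=xyz=1\rangle,\qquad 1/a+1/b+1/c<1,$$
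and an irreducible Dynkin diagram $X$. By deforming representations of $T$, Larsen, Lubotzky and Marion \cite{LLM1,LLM2} proved that, outside an explicit list of pairs $(T,X)$, there is an $f_0$ such that the simple group $X(p^f)$ is a quotient of $T$ for all large primes $p$ and all multiples $f$ of $f_0$. The rigid pairs behave in the opposite way. There Marion's conjecture \cite{Marion} asserts that only finitely many $f$ occur for each $p$; see \cite{LLM1,JLM}.

An epimorphism $\phi:T\to G$ onto a finite group is the monodromy of a $G$-cover of $\PP^1$ branched over $0,1,\infty$. The group $\Gal(\overline\Q/\Q)$ therefore permutes these epimorphisms, taken up to conjugation in $G$. We call the size of the orbit of $\phi$ its \emph{degree}. If $G$ has trivial center, this is the degree of the smallest number field $K$ for which $\phi$ comes from a regular $G$-extension of $K(t)$. The rigidity method in inverse Galois theory \cite{MM} rests on the fact that rigid triples of rational classes have degree one. Deformation theory supplies far more epimorphisms, and one would like to know whether some of them realize $X(p^f)$ over $\Q$ for large $f$. The usual obstruction, irrationality of the three conjugacy classes, does not grow with $f$ when $a,b,c$ are fixed.

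We show that nevertheless the answer is no. Over a number field every triple behaves like a rigid one. The reason is a general finiteness theorem. Let $U$ be a smooth, geometrically connected variety over a field $K$ of characteristic zero. Write $\Irr_n(U,p)$ for the set of isomorphism classes of continuous irreducible representations
$$\rho:\pi_1(U_{\overline K})\to\GL_n(\overline\F_p).$$
The absolute Galois group $G_K$ acts on this set, and $\deg\rho$ denotes the size of the orbit of $\rho$. By GRH we mean the Riemann hypothesis for Dedekind zeta functions.

\begin{thm}\label{t:main}
Let $K$ be a number field. There is a constant $\gamma=\gamma(K,U,n)$ such that the following hold for every odd prime $p$ and every integer $D\ge1$.
\begin{enumerate}[(i)]
\item At most $(2D)^{\gamma D}$ elements of $\Irr_n(U,p)$ have degree at most $D$.
\item Under GRH, there are at most $(2D\log p)^{\gamma}$ such elements.
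\end{enumerate}
\end{thm}

No bound is imposed on the field generated by the traces of $\rho$ or on its local monodromy, and the unconditional bound (i) does not depend on $p$.

In what follows, a \emph{simple group of type $X$ over $\F_{p^f}$} is $X(p^f)$ or one of its twisted forms.

\begin{thm}\label{t:three}
There is a constant $\gamma=\gamma(X)$ with the following property. Let $p$ be odd and let $K$ be a number field of degree $D$. If a simple group of type $X$ over $\F_{p^f}$ is the Galois group of a regular extension of $K(t)$ with three branch points, then
$$f\le(2D)^{\gamma D}.$$
Under GRH, also $f\le(2D\log p)^\gamma$.
\end{thm}

For example, there is an absolute bound on the exponent $f$ of a group $E_8(p^f)$, $p$ odd, realized by a three-point cover over $\Q$, whether the cover is rigid or not.

\begin{cor}\label{c:triangle}
There is a constant $\gamma=\gamma(X)$ such that for every triangle group $T$, every odd prime $p$ and every $D$, the epimorphisms of degree at most $D$ from $T$ onto simple groups of type $X$ in characteristic $p$ have at most $(2D)^{\gamma D}$ distinct kernels. Moreover, the degree of an epimorphism $T\to X(p^f)$ tends to infinity with $f$, uniformly in $T$ and in the odd prime $p$.
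\end{cor}

With more branch points, a large exponent forces the branch locus to degenerate at a long run of primes.

\begin{thm}\label{t:many}
There is a constant $\gamma=\gamma(X,m)$ with the following property. Let $p$ be odd, and suppose that a simple group of type $X$ over $\F_{p^f}$ is the Galois group of a regular extension of $\Q(t)$ with $m$ branch points. Then for every prime $\ell\ne p$ with $\gamma<\ell<f^{1/\gamma}$, two branch points coincide modulo a prime above $\ell$.
\end{thm}

The case $n=D=1$ of Theorem \ref{t:main}(i) is the finiteness theorem of Katz and Lang \cite{KL}. In higher rank, Litt \cite{Litt} proved finiteness for semisimple arithmetic local systems with coefficients in a fixed finite extension of $\Q_p$; the residue field of the coefficients, which we wish to bound, is given there in advance. For varieties over a finite field there are Deligne's theorem with coefficients $\overline\Q_p$ (see \cite{EK}) and the mod $p$ theorems of B\"ockle--Khare \cite{BK} and Luo \cite{Luo}.

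We reduce to the finite field case by working modulo an auxiliary prime $\ell$. A $G$-cover reduces well at a good prime $\ell$ not dividing $|G|$. However, every fixed $\ell$ divides $|X(p^f)|$ for many $p^f$, and the Sylow $\ell$-subgroups need not be cyclic and can have arbitrarily large exponent. The criteria of Raynaud \cite{Raynaud}, Obus \cite{Obus} and Phillips \cite{Phillips} require cyclic Sylow subgroups and special base curves, so they do not suffice. The argument has three parts.

\begin{enumerate}[(i)]
\item In \S\ref{s:disc} we show that a fiber of a cover is no more ramified than a suitable generic fiber.
\item In \S\ref{s:good} we deduce that a representation of dimension $n$ and degree at most $D$ has good reduction at every good prime $\ell\neq p$ with $\ell>n!\,D+1$.
\item In \S\ref{s:def} we deform the reduced representation to characteristic zero and count automorphic forms.
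\end{enumerate}
These are assembled in \S\ref{s:global}.

The deformation argument in (iii) is de Jong's \cite{dJ}. Part (i) is a mixed characteristic analogue of the semicontinuity of the $\delta$-invariant of a curve. It uses generic points with perfect residue field, as in Borger \cite{Borger}, and chains of lattices, as in Zhu \cite{Zhu}. The guiding idea in (ii) is that the leading term of wild ramification is regular on the special fiber, and hence constant. In abelian situations this idea appears in work of Kato \cite{Kato} and Bright--Newton \cite{BN}.

\section{Preliminary results}\label{s:prelim}

Throughout, $p$ and $\ell$ are distinct primes. A \emph{marked curve} of type $(g,m)$ is a smooth proper curve $\cC$, with geometrically connected fibers of genus $g$, together with a divisor $\cZ$ which is finite \'etale of degree $m$ over the base. We put $\cU=\cC\setminus\cZ$. Over a discrete valuation ring, $C$ and $U$ denote the generic fibers of $\cC$ and $\cU$. The tame fundamental group is written $\pi_1^t$.

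We need three theorems from the literature. The first is Grothendieck's \cite[Exp.~XIII]{SGA1}.

\begin{thm}\label{t:sp}
Let $(\cC,\cZ)$ be a marked curve over a complete discrete valuation ring with fraction field $K$ of characteristic zero and perfect residue field $k$. There is a surjection
$$\spe:\pi_1(U_{\overline K})\to\pi_1^t(\cU_{\overline k})$$
compatible with the outer actions of $G_K$ and $G_k$. If $k=\overline k$ and $\cO_1$ is the valuation ring of a finite extension of $K$, then $\pi_1(U_{\overline K})\to\pi_1(\cU_{\cO_1})$ factors through $\spe$.
\end{thm}

The second was conjectured by de Jong \cite{dJ}, who proved it for $n\le2$ and reduced it to the case of projective curves. For odd $p$ it is due to Gaitsgory \cite{Gaitsgory}, whose main text treats $p>2n$ and whose appendix treats the other odd primes.

\begin{thm}\label{t:dj}
Let $\cU$ be a smooth geometrically connected curve over a finite field $\F_q$ of characteristic $\ell$, and let $\F$ be a finite field of odd characteristic $p$. Every continuous representation $\pi_1(\cU)\to\GL_n(\F[[t]])$ has finite image on $\pi_1(\cU_{\overline\F_q})$.
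\end{thm}

The third is Lafforgue's \cite[Th\'eor\`eme VI.9, Corollaire VII.5]{Lafforgue}.

\begin{thm}\label{t:laf}
Let $F$ be a global function field of characteristic $\ell$, and fix an isomorphism $\overline\Q_p\cong\mathbb C$. The irreducible $n$-dimensional $\overline\Q_p$-representations of $G_F$ which are almost everywhere unramified and have determinant of finite order correspond bijectively to the cuspidal automorphic representations of $\GL_n(\mathbb A_F)$ with central character of finite order. The bijection matches determinants with central characters and preserves local conductors.
\end{thm}

From now until the end of the proof of Theorem \ref{t:good}, $k$ is an algebraically closed field of characteristic $\ell$, and $K$ is an extension of $W(k)[1/\ell]$ of finite degree $e$. Let $\cO$ be its valuation ring, $\pi$ a uniformizer, and $v$ the valuation of $\overline K$ with $v(\pi)=1$. Let $\zeta$ be a primitive $\ell$-th root of unity and put $\lambda=\zeta-1$.

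We write $G_K^u$ for the ramification groups in the upper numbering, so that $G_K^u=G_K$ for $u\le0$. The \emph{break} of a nontrivial character of finite order is the largest $u$ for which it is nontrivial on $G_K^u$. Characters of $\ell$-power order are written additively, with values in $\Q_\ell/\Z_\ell$. The following facts are classical.

\begin{lem}\label{l:ram}
\begin{enumerate}[(i)]
\item The group $G_K$ has cohomological dimension one. In particular, $\Hom(G_K,\Q_\ell/\Z_\ell)$ is divisible.
\item If $r$ is a continuous homomorphism from $G_K$ to a finite group, then the different of the extension cut out by $r$ has valuation
$$\int_{-1}^\infty\Bigl(1-\frac1{|r(G_K^u)|}\Bigr)\,du.$$
\item Suppose that $\zeta\in K$, and that $z\in K$ has $v(z)=-j$, where $0<j<\ell e/(\ell-1)$ and $\ell\nmid j$. Then the Kummer character of $1+\lambda^\ell z$ has order $\ell$ and break $j$.
\item If $\eta$ has order $\ell^h$ and $\ell^{h-1}\eta$ has break $j>e/(\ell-1)$, then $\eta$ has break $j+(h-1)e$.
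\end{enumerate}
\end{lem}

For (i)--(iii) see \cite[Chapters IV and X]{SerreLF}. For (iv) see \cite{Marshall}; it also follows from Serre's class field theory \cite{SerreAC}, since for $i>e/(\ell-1)$ the $\ell$-th power map takes the $i$-th unit group isomorphically onto the $(i+e)$-th.

For $\ell\nmid N$, put $K_N=K(\pi^{1/N})$. Then
\begin{equation}\label{e:tame}
G_{K_N}^{Nu}=G_K^u\qquad(u>0).
\end{equation}
We measure breaks over $K_N$ on the scale of $K$, that is, we divide them by $N$. With this convention, (iii) and (iv) hold over $K_N$ as stated, except that the condition $\ell\nmid j$ becomes $\ell\nmid Nj$.

\begin{cor}\label{c:dense}
If $e/(\ell-1)<u_0<u_1$, then $G_K^{u_0}/G_K^{u_1}$ is infinite.
\end{cor}

\begin{proof}
Take $N$ prime to $\ell$ and divisible by $\ell-1$, so that $\zeta\in K_N$. By parts (i), (iii) and (iv) of the lemma, $G_{K_N}$ has a character with break $i/N+(h-1)e$ whenever $h\ge1$, $\ell\nmid i$ and
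$$\frac e{\ell-1}<\frac iN<\frac e{\ell-1}+e.$$
As $N$ varies, these numbers are dense in $(e/(\ell-1),\infty)$. By \eqref{e:tame}, the filtration of $G_K$ jumps at each of them.
\end{proof}

Finally, let $\cE_K$ be the bounded Robba ring. It consists of the series $z=\sum_{i\in\Z}z_it^i$ over $K$ for which $v(z_i)$ is bounded below and, for some $\epsilon>0$, $v(z_i)+\epsilon i\to\infty$ as $i\to-\infty$. It is a henselian field for the valuation $w(z)=\min v(z_i)$, with residue field $k((t))$; see \cite[\S15.1]{Kedlaya}.

\begin{lem}\label{l:eval}
Let $0\ne z\in\cE_K\otimes_KK(\zeta)$, and let $i_0$ be the least index with $v(z_{i_0})=w(z)$. For all large $N$, the series $z$ converges at $t=\pi^{1/N}$, and its value has valuation $w(z)+i_0/N$.
\end{lem}

\begin{proof}
Convergence is clear, and the terms with $i>i_0$ have larger valuation than the term with $i=i_0$. For $i<i_0$, the numbers $v(z_i)-w(z)$ have a positive lower bound, and the numbers $v(z_i)+\epsilon i$ are bounded below. Now $v(z_i)+i/N$ is the convex combination of $v(z_i)$ and $v(z_i)+\epsilon i$ in which the latter has weight $1/(N\epsilon)$. For large $N$ it therefore exceeds $w(z)+i_0/N$, for all $i<i_0$ at once.
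\end{proof}

\section{Discriminants at generic points}\label{s:disc}

Let $\cC$ be a smooth proper curve over $\cO$ with geometrically connected fibers. Let $k'$ be an algebraic closure of the function field of $\cC_k$. Put $\cO'=\cO\otimes_{W(k)}W(k')$ and $K'=\cO'[1/\pi]$. Eisenstein polynomials over $K$ remain Eisenstein over $K'$, so $G_{K'}^u$ maps onto $G_K^u$ for every $u$. A point of $C(K')=\cC(\cO')$ is called \emph{generic} if it reduces to the generic point of $\cC_k$. For a finite \'etale scheme over $K$ or $K'$, we let $d(\cdot)$ denote the valuation of the discriminant of its maximal order.

\begin{lem}\label{l:semi}
Let $Y\to C$ be finite \'etale. For every $x\in C(K)$ there is a generic point $y$ with $d(Y_x)\le d(Y_y)$.
\end{lem}

\begin{proof}
Let $\bar x$ be the reduction of $x$, and let $V$ be a valuation ring of $k'$ dominating the local ring of $\cC_k$ at $\bar x$. It is perfect and has residue field $k$. The ring $A=\cO\otimes_{W(k)}W(V)$ is local, $\pi$-torsion free and $\pi$-adically complete, with $A/\pi=V$. It maps onto $\cO$ and embeds in $\cO'$. Since $A/\pi\to\cO'/\pi$ is injective,
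\begin{equation}\label{e:int}
A[1/\pi]\cap\cO'=A.
\end{equation}
Choose an \'etale coordinate $t$ on $\cC$ near $\bar x$ with $t(x)=0$. The tautological point $\bar y\in\cC(V)$ lifts to a point $y\in\cC(A)$ at which $t$ equals the Teichm\"uller representative of $t(\bar y)$. The image of $y$ in $\cC(\cO)$ reduces to $\bar x$ and has $t=0$, so it is $x$. Its image in $\cC(\cO')$, again denoted $y$, is generic.

The normalization of $\cC$ in $Y$ is a normal surface, finite over a regular one, and so it is flat over $\cC$. Its discriminant vanishes only on the irreducible divisor $\cC_k$, and is thus locally a unit times $\pi^{d_0}$ for a fixed $d_0$. Pulling back along $y$, we obtain a finite free $A$-algebra $B$ of discriminant $\pi^{d_0}$. Let $\widetilde B$ be the maximal order of $B\otimes_AK'$, and choose a chain of $\cO'$-lattices
$$B\otimes_A\cO'=L_0\subset L_1\subset\dots\subset L_\delta=\widetilde B$$
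whose successive quotients have length one. Then $d(Y_y)=d_0-2\delta$.

We construct free $A$-modules $B=M_0\subset\dots\subset M_\delta\subset B[1/\pi]$ with $M_i\otimes_A\cO'=L_i$. Given $M_i$, the space $\pi L_{i+1}/\pi L_i$ is a line in $(M_i/\pi M_i)\otimes_Vk'$. As $V$ is a valuation ring, this line is spanned by a member of some basis of $M_i/\pi M_i$. Lift that basis to $M_i$ and divide the distinguished member by $\pi$. The span of the resulting vectors is $M_{i+1}$.

The structure constants of multiplication in a basis of $M_\delta$ lie in $A[1/\pi]$. They also lie in $\cO'$, because $\widetilde B$ is a ring. By \eqref{e:int}, $M_\delta$ is an $A$-algebra. Its discriminant is $\pi^{d_0-2\delta}$. Hence $M_\delta\otimes_A\cO$ is an order of that discriminant in the algebra of $Y_x$, and $d(Y_x)\le d_0-2\delta$.
\end{proof}

The discriminant only measures an average of the ramification. To isolate the highest breaks, we multiply the cover by a suitable constant one.

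Let $H$ be an open normal subgroup of $G_K$. Write $H_u=H\cap G_K^u$, and let $H'_u$ be the group of elements of $G_{K'}^u$ whose image lies in $H$. If $\rho$ is a homomorphism on $\pi_1(C)$ and $x$ is a point of $C$ over some field, then $\rho_x$ denotes the induced homomorphism on the Galois group of that field.

\begin{prop}\label{p:max}
Let $\rho:\pi_1(C)\to\Gamma$ be a continuous homomorphism to a finite group, and let $s\ge e/(\ell-1)$. Suppose that $\rho_y(H'_u)=1$ for all generic $y$ and all $u>s$. Then $\rho_x(H_u)=1$ for all $x\in C(K)$ and all $u>s$.
\end{prop}

\begin{proof}
Suppose that $\rho_x(H_{u_2})\ne1$ with $u_2>s$, and choose $s<u_0<u_1<u_2$. Let $J$ be the intersection of $H$ with an open normal subgroup of $G_K$ containing $G_K^{u_1}$. The function
$$I(u)=[G_K^u:J_u]=[G_{K'}^u:J'_u]$$
is nonincreasing. For $u\ge u_1$ we have $J_u=H_u$, so $I(u_1)$ does not depend on $J$. By Corollary \ref{c:dense}, we can choose $J$ to make $I(u_0)$ as large as we like.

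Let $Y\to C$ be the $(\Gamma\times G_K/J)$-torsor defined by $\rho$ and the projection to $G_K/J$. The image of $G_K^u$ at $x$ has order $I(u)\,|\rho_x(J_u)|$, and similarly at a generic point $y$. So Lemma \ref{l:ram}(ii) gives
$$\frac{d(Y_x)-d(Y_y)}{\deg(Y/C)}=\int_{-1}^\infty\Bigl(\frac1{|\rho_y(J'_u)|}-\frac1{|\rho_x(J_u)|}\Bigr)\frac{du}{I(u)}.$$
The integrand is at least $-1/I(u_0)$ for $u\le u_0$. It is nonnegative for $u>u_0$, and at least $1/(2I(u_1))$ on $[u_1,u_2]$. The integral is therefore at least
$$\frac{u_2-u_1}{2I(u_1)}-\frac{u_0+1}{I(u_0)},$$
which is positive for a suitable $J$. Then $d(Y_x)>d(Y_y)$ for every generic $y$, contrary to Lemma \ref{l:semi}.
\end{proof}

\section{Good reduction over fields of small ramification}\label{s:good}

\begin{thm}\label{t:good}
Let $(\cC,\cZ)$ be a marked curve over $\cO$, and let $\rho:\pi_1(U)\to\GL_n(\overline\F_p)$ be a continuous representation. If $e\cdot n!<\ell-1$, then the restriction of $\rho$ to $\pi_1(U_{\overline K})$ factors through $\spe$.
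\end{thm}

Let $F=K(C)$. Let $w$ be the valuation of $F$ given by the special fiber, with $w(\pi)=1$. Extend it to $\overline F$, and let $F^h\subset\overline F$ be the henselization. Suppose that $L/F^h$ is finite and unramified. Its residue field $\kappa$ is then a function field in one variable over $k$. We denote by
$$\cN\subset\Hom(G_L,\Q_\ell/\Z_\ell)$$
the sum of the group of unramified characters and the group of \emph{constant} characters, those coming from $G_K$. Both $G_\kappa$ and $G_K$ have $\ell$-cohomological dimension at most one, so $\cN$ is divisible.

\begin{lem}\label{l:kummer}
Suppose that $e<\ell-1$, and let $\theta\notin\cN$ be a character of $G_L$ of order $\ell$. After adding a constant character killed by $\ell$, the restriction of $\theta$ to $L(\zeta)$ is the Kummer character of
$$1+\lambda^\ell\pi^{-j}\alpha,$$
where $j$ is an integer with $1\le j\le e$, and $\alpha$ is a unit of $L(\zeta)$ whose residue lies in $\kappa\setminus k$.
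\end{lem}

\begin{proof}
We have $K(\zeta)=K(\varpi)$ with $\varpi^d=\pi$, where $d\mid\ell-1$, and $d>1$ because $e<\ell-1$. The extension $L(\zeta)/L$ is totally ramified of degree $d$. Its group $\Delta$ acts on $\varpi$ through a faithful character $\tau$, which we view as taking values in $\F_\ell^\times$. The element $\lambda$ has $\varpi$-adic valuation $e'=ed/(\ell-1)$, so the cyclotomic character of $\Delta$ is $\omega=\tau^{e'}$. It is nontrivial.

Kummer theory identifies $\Hom(G_L,\Z/\ell)$ with the $\omega$-eigenspace of
$$Q=L(\zeta)^\times/L(\zeta)^{\times\ell}.$$
Let $Q_i$ be the image in $Q$ of the $i$-th unit group. The group $\Delta$ acts trivially on $Q/Q_1$, and through $\tau^i$ on $Q_i/Q_{i+1}$. The classes in $Q_{\ell e'}$ give unramified characters. Hence the class of $\theta$ lies in $Q_i\setminus Q_{i+1}$ for some $i$ with $0<i<\ell e'$ and $i\equiv e'\equiv\ell e'\pmod d$. Write $i=\ell e'-jd$. Then
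$$1\le j<\frac{\ell e}{\ell-1}<e+1,$$
and $\theta$ is represented by $1+\lambda^\ell\pi^{-j}\alpha$ for some unit $\alpha$.

Suppose that $\alpha$ has the same residue as some $\alpha_0\in\cO$. The $\omega$-component of the class of $1+\lambda^\ell\pi^{-j}\alpha_0$ is a constant character with the same image in $Q_i/Q_{i+1}$ as $\theta$. Subtracting it increases $i$. Since $\theta\notin\cN$, we never reach $Q_{\ell e'}$, so the process stops at a representative of the required form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:good}]
By purity of the branch locus and Theorem \ref{t:sp}, it is enough to prove:
\begin{equation}\label{e:goal}
\text{after a finite extension of $K$, the representation $\rho$ is unramified at $w$.}
\end{equation}

\emph{Step 1: removing the marked points.}
The local monodromy at a point of $\cZ_K$ has order prime to $\ell$, by the branch cycle argument (compare \cite[4.2.13]{Raynaud}). Indeed, the point is $K$-rational, so an element $\sigma$ of order $\ell$ in the local monodromy group would be conjugate to $\sigma^i$ for every $i$ in the image of the cyclotomic character $G_K\to\F_\ell^\times$. It would then have at least $(\ell-1)/e>n$ distinct eigenvalues.

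Let $N_0$ be a common multiple of the orders of the local monodromies, prime to $\ell$. Add disjoint sections to $\cZ$ until its degree is a positive multiple of $N_0$. As $\cO$ is strictly henselian, the line bundle of $\cZ$ has an $N_0$-th root. The associated cyclic cover of $\cC$ is smooth over $\cO$ with connected fibers, totally ramified along $\cZ$, and \'etale elsewhere. By Abhyankar's lemma, the pullback of $\rho$ extends over its whole generic fiber. The cover is \'etale at $w$, so passing to it does not affect \eqref{e:goal}. We may therefore assume that $\rho$ is a representation of $\pi_1(C)$.

\medskip
\emph{Step 2: the wild characters.}
Let $P\subset G_{F^h}$ be the wild inertia group. As $\ell>n$ and $\ell\ne p$, the restriction $\rho|_P$ is a sum of $n$ characters. The group $G_{F^h}$ permutes the characters that occur. The kernel of this action contains $P$, so it corresponds to a tamely ramified extension $L/F^h$ of degree dividing $n!$. Replace $K$ by $K_{n!}$ and $L$ by $LK_{n!}$. Now $e<\ell-1$, and $L/F^h$ is unramified by Abhyankar's lemma.

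The group $G_L/P$ is an extension of $G_\kappa$ by a group of order prime to $\ell$, so its $\ell$-cohomological dimension is at most one. By inflation and restriction, the characters of $P$ in $\rho$ extend to
$$\chi_1,\dots,\chi_n\in\Hom(G_L,\Q_\ell/\Z_\ell).$$
If they all lie in $\cN$, a finite extension of $K$ makes $\rho$ tamely ramified at $w$. A further tame extension then gives \eqref{e:goal}. We assume from now on that some $\chi_i$ is not in $\cN$, and derive a contradiction.

Let $\ell^{h_i}$ be the order of $\chi_i$ modulo $\cN$. Since $\cN$ is divisible, we can write
\begin{equation}\label{e:decomp}
\chi_i=\eta_i+\psi_i+\nu_i,
\end{equation}
where $\eta_i$ has order $\ell^{h_i}$, $\psi_i$ is constant, and $\nu_i$ is unramified. When $h_i>0$, the character $\theta_i=\ell^{h_i-1}\eta_i$ has order $\ell$ and is not in $\cN$. By divisibility we may move a constant character from $\psi_i$ to $\eta_i$ so that $\theta_i$ has the form given in Lemma \ref{l:kummer}, with data $j_i$ and $\alpha_i$. Put
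$$s=\max_{h_i>0}\bigl(j_i+(h_i-1)e\bigr),\qquad H=\bigcap_i\ker\psi_i\subset G_K,$$
and number the characters so that the maximum is attained at $i=1$. Note that $j_i\ge1>e/(\ell-1)$ and $\ell\nmid j_i$.

Below, $N$ ranges over the multiples of $\ell-1$ which are prime to $\ell$. Thus $\zeta\in K_N$.

\medskip
\emph{Step 3: generic points.}
Let $y$ be a generic point of $C$ over $K'_N=K'(\pi^{1/N})$. It embeds $(F,w)$ in $K'_N$ as a valued field. Extend this embedding to algebraic closures, compatibly with the valuations. We obtain a homomorphism $r$ from $G_{K'_N}$ to the inertia group of $G_L$, with $\rho_y\cong\rho\circ r$. For $u>0$, it maps the pro-$\ell$ group $G_{K'}^u$ into $P$. By \eqref{e:decomp}, the restriction of $\rho_y$ to $H'_u$ is the sum of the characters $\eta_i\circ r$.

If $h_i>0$, then $\alpha_i$ maps to a unit of $K'_N$. By Lemma \ref{l:ram}(iii) and (iv), $\theta_i\circ r$ has break $j_i$, and $\eta_i\circ r$ has break $j_i+(h_i-1)e\le s$. So $\rho_y(H'_u)=1$ for $u>s$. Proposition \ref{p:max}, applied over $K_N$, and \eqref{e:tame} now give
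\begin{equation}\label{e:bound}
\rho_x(H_u)=1\qquad\text{for all $x\in C(K_N)$ and all $u>s$.}
\end{equation}

\medskip
\emph{Step 4: points near a pole.}
The residue of $\alpha_1$ is not constant, so it has a pole, of order $\mu\ge1$ say, at some place of $\kappa/k$. Let $t\in L$ lift a uniformizer at this place. The completion of $\kappa$ there is $k((t))$, and $\kappa/k(t)$ is finite and separable. The restriction of $w$ to $K(t)$ is the Gauss valuation. A discrete valuation in characteristic zero has no defect, so $L$ is the unramified extension of $K(t)^h$ with residue field $\kappa$. Since $\cE_K$ is henselian, the inclusion $K(t)\subset\cE_K$ extends to an embedding $L\subset\cE_K$ which lifts $\kappa\subset k((t))$.

Choose a finite Galois extension $M/F$ which splits $\rho$ and is so large that $\eta_1,\psi_1,\nu_1$ and the $\chi_i$ factor through the image $\Gamma$ of $G_L$ in $\Gal(M/F)$. We also ask that $M$ contain $\zeta$, $\alpha_1$, an $\ell$-th root of $1+\lambda^\ell\pi^{-j_1}\alpha_1$, and the fixed field of $H$. Put $F_1=M^\Gamma=M\cap L$, so that $\alpha_1\in F_1(\zeta)$. Let $\Gamma_0\subset\Gamma$ be the inertia group. Its unique Sylow $\ell$-subgroup $\Gamma_1$ is the image of $P$. Write $M^{\Gamma_0}=F_1(\beta)$, where the minimal polynomial of $\beta$ has $w$-integral coefficients and unit discriminant.

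Let $R\subset F_1$ be a normal, finitely generated $K$-algebra with fraction field $F_1$. After localizing, we may assume that its integral closure $R_M$ in $M$ is \'etale over $R$ and contains the elements just listed. For large $N$, evaluation at $t=\pi^{1/N}$ defines a homomorphism $R\to K_N$, and hence a point $x\in C(K_N)$. Extend it to a homomorphism $R_M\to\overline K$ which is the identity on $M\cap\overline K$; this is possible because $K$ is algebraically closed in $L$. We obtain $r:G_{K_N}\to\Gamma$ with
$$\rho_x\cong\rho\circ r,\qquad\psi_1\circ r=\psi_1|_{G_{K_N}}.$$
Since $\ell\ge3$ and $\ell\nmid j_1$, we can take $N$ arbitrarily large with $\ell\nmid Nj_1+\mu$. We make three observations for such $N$.

First, $r(G_K^1)\subset\Gamma_1$. Indeed, by Lemma \ref{l:eval}, the values of the coefficients of the minimal polynomial of $\beta$ have valuation at least $-O(1/N)$, and the value of its discriminant is nonzero, of valuation $O(1/N)$. Multiplying the value of $\beta$ by a bounded power of $\pi^{1/N}$ makes it integral. So the extension of $K_N$ cut out by $r$ modulo $\Gamma_0$ has different of valuation $O(1/N)$. If $r(G_K^1)$ were not contained in $\Gamma_0$, this valuation would be at least $1/2$, by Lemma \ref{l:ram}(ii) and \eqref{e:tame}. Thus the $\ell$-group $r(G_K^1)$ lies in $\Gamma_0$, and hence in $\Gamma_1$. By \eqref{e:decomp} it follows that, for $u\ge1$, the restriction of $\eta_1\circ r$ to $H_u$ is a constituent of $\rho_x|_{H_u}$.

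Second, the value of $\alpha_1$ has valuation $-\mu/N$, by Lemma \ref{l:eval}. As $j_1\le e$, we have $j_1+\mu/N<\ell e/(\ell-1)$ for large $N$. By Lemma \ref{l:ram}(iii) and (iv), $\theta_1\circ r$ has break $j_1+\mu/N$, and $\eta_1\circ r$ has break
$$u=s+\mu/N.$$

Third, the filtration of the finite group $G_K/H$ has finitely many jumps. Put $u'=s+2\mu/N$. For large $N$, the groups $G_K^u$ and $G_K^{u'}$ have the same image in $G_K/H$, and so $G_K^u=H_u\,G_K^{u'}$.

The character $\eta_1\circ r$ is nontrivial on $G_K^u$ and trivial on $G_K^{u'}$. It is therefore nontrivial on $H_u$, and $\rho_x(H_u)\ne1$. This contradicts \eqref{e:bound}.
\end{proof}

We now drop the assumption that the residue field is algebraically closed.

\begin{cor}\label{c:good}
Let $K/\Q_\ell$ be a finite extension with ramification index $e$, where $e\cdot n!<\ell-1$. Let $(\cC,\cZ)$ be a marked curve over its valuation ring. Then every $\rho\in\Irr_n(U,p)$ fixed by $G_K$ factors through $\spe$.
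\end{cor}

\begin{proof}
Replace $K$ by the completion of its maximal unramified extension. Then $U$ has a $K$-point, and $\pi_1(U)=\pi_1(U_{\overline K})\rtimes G_K$. By Schur's lemma, the intertwiners between $\rho$ and its conjugates form a projective representation of $G_K$. It is continuous, because $G_K$ acts continuously on the finite group $\pi_1(U_{\overline K})/\ker\rho$. It lifts to $\GL_n(\overline\F_p)$, since $H^2(G_K,\overline\F_p^\times)=0$ by Lemma \ref{l:ram}(i). So $\rho$ extends to $\pi_1(U)$, and Theorem \ref{t:good} applies.
\end{proof}

\section{The deformation method over a finite field}\label{s:def}

In this section $(\cC,\cZ)$ is a marked curve of type $(g,m)$, with $m\ge1$, over a finite field $\F_q$ of characteristic $\ell$. Put $\Pi=\pi_1^t(\cU_{\overline\F_q})$. A lift $\varphi$ of Frobenius gives a decomposition $\pi_1^t(\cU)=\Pi\rtimes\widehat\Z$. The next lemma is a tame version of a result of de Jong \cite[\S3]{dJ}; we recall the argument.

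\begin{lem}\label{l:lift}
Let $p$ be odd, and let $\bar\rho:\Pi\to\GL_n(\overline\F_p)$ be a continuous irreducible representation whose class is fixed by $\varphi$. Then $\bar\rho$ is the reduction of the restriction to $\Pi$ of a continuous representation of $\pi_1^t(\cU)$ over the integers of a finite extension of $\Q_p$.
\end{lem}

\begin{proof}
Realize $\bar\rho$ over a finite field $\F$. The kernel of $\pi_1(\cU_{\overline\F_q})\to\Pi$ is topologically generated by pro-$\ell$ groups. Hence $H^2(\Pi,\mathrm{Ad}\,\bar\rho)$ embeds in $H^2(\cU_{\overline\F_q},\mathrm{Ad}\,\bar\rho)$, which vanishes because $\cU$ is affine. By \cite{Mazur}, the universal deformation ring of $\bar\rho$ is a power series ring
$$R=W(\F)[[x_1,\dots,x_h]],$$
topologically generated over $W(\F)$ by traces. The element $\varphi$ induces an automorphism $\Phi$ of $R$. Put
$$S=R/(\Phi(x_1)-x_1,\dots,\Phi(x_h)-x_h).$$
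Then $\dim S\ge1$. Over $S$, the universal deformation is conjugate to its twist by $\varphi$. As $\GL_n(S)$ is profinite, sending $\varphi$ to a conjugating matrix extends it to a continuous representation $\pi_1^t(\cU)\to\GL_n(S)$.

Suppose that $\dim S/pS>0$. Then there is a local homomorphism $S\to\F'[[t]]$, with $\F'$ finite, whose image is not contained in $\F'$. By Theorem \ref{t:dj}, the resulting representation has finite image on $\Pi$, so its traces on $\Pi$ lie in $\F'$. This is impossible, since traces generate $R$. Thus $S/pS$ is finite, and $S$ is a finite $W(\F)$-module of Krull dimension one. It therefore maps to the integers of a finite extension of $\Q_p$.
\end{proof}

\begin{prop}\label{p:count}
There is a constant $\gamma_0=\gamma_0(n,g,m)$ such that, for every odd $p\ne\ell$, at most $q^{\gamma_0}$ classes of continuous irreducible representations $\Pi\to\GL_n(\overline\F_p)$ are fixed by $\varphi$.
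\end{prop}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $n,g,m$. Let $F=\F_q(\cC)$, and fix an id\`ele $\xi$ of degree one. Lift each fixed class by Lemma \ref{l:lift}. After twisting by a character of $\widehat\Z$, we may assume that the determinant of the lift is trivial on $\xi$; by class field theory it then has finite order. The lift is tame, so its conductor divides $n\cZ$. By Theorem \ref{t:laf} and \cite{JPS}, it corresponds to a cuspidal representation having a nonzero vector fixed by the principal congruence subgroup $\mathcal K$ of level $n\cZ$. Distinct classes give distinct cuspidal representations. So it suffices to bound the dimension of the space of cusp forms on
$$\GL_n(F)\backslash\GL_n(\mathbb A_F)/\mathcal K\,\xi^{\Z}.$$
This set classifies bundles $E$ of rank $n$ on $\cC$ with a trivialization over $n\cZ$, up to twisting by powers of a fixed line bundle of degree one.

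We use Harder's argument \cite{Harder}. Suppose that two consecutive Harder--Narasimhan slopes of $E$ differ by more than $2g-2+nm$, and let $E'\subset E$ be the corresponding step of the filtration. By Serre duality,
$$H^1\bigl(\cC,\mathcal{H}om(E/E',E')(-n\cZ)\bigr)=0.$$
This says that the constant term of a form along the parabolic subgroup defined by $E'$, evaluated at $E$, is the integral of a constant function. Hence every cusp form vanishes at $E$.

After twisting, the bundles that remain have bounded slopes. By Riemann--Roch and induction on the rank, each is an iterated extension of line bundles of bounded degree. There are at most $(1+\sqrt q)^{2g}$ line bundles of each degree, the extension groups have bounded dimension, and a bundle has at most $q^{n^3m}$ trivializations over $n\cZ$. So the cusp forms are supported on a set of size at most $q^{\gamma_0}$, with $\gamma_0$ bounded.
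\end{proof}

\section{Number fields}\label{s:global}

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume that $\dim U>0$. By the Lefschetz theorem \cite[Part II, \S5.1]{GM}, a general linear section of an affine open subset of $U$ gives a smooth, geometrically connected affine curve over $K$ whose geometric fundamental group maps onto that of $U$. Restriction to this curve is injective and $G_K$-equivariant on $\Irr_n$. So we may assume that $U$ is an affine curve, of type $(g,m)$ say.

Fix a finite set $\Sigma_0$ of primes, containing those ramified in $K$, outside which $U$ comes from a marked curve. Let $\Sigma$ consist of $\Sigma_0$, the prime $p$, and all primes up to $n!\,D+1$. Let $\mathfrak l$ be a prime of $K$ above some $\ell\notin\Sigma$, and fix a decomposition group $G_{K_{\mathfrak l}}\subset G_K$. If $\deg\rho\le D$, then $\rho$ is fixed by the Galois group of an extension of $K_{\mathfrak l}$ of degree at most $D$. Its ramification index over $\Q_\ell$ is at most $D$. By Corollary \ref{c:good},
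\begin{equation}\label{e:all}
\text{every $\rho$ of degree at most $D$ factors through $\spe$ at $\mathfrak l$.}
\end{equation}
By Theorem \ref{t:sp}, $G_{K_{\mathfrak l}}$ acts on these representations through its unramified quotient.

(i) By Bertrand's postulate we can choose $\ell\notin\Sigma$ with $\ell\le\gamma_1D$, where $\gamma_1$ depends only on $n$ and $\Sigma_0$. Let $q\le(\gamma_1D)^{[K:\Q]}$ be the norm of $\mathfrak l$. Each $\rho$ of degree at most $D$ gives a representation of the tame fundamental group of the reduction which is fixed by the Frobenius of $\F_{q^i}$ for some $i\le D$. By Proposition \ref{p:count}, the number of such $\rho$ is at most
$$\sum_{i=1}^Dq^{\gamma_0i}\le D\,(\gamma_1D)^{\gamma_0[K:\Q]D}\le(2D)^{\gamma D}$$
for a suitable $\gamma$.

(ii) Implied constants may depend on $K,U,n$. Let $\deg\rho\le D$, and let $E$ be the fixed field of the stabilizer of $\rho$. Put $n_E=[E:\Q]=O(D)$. By \eqref{e:all}, applied to all conjugates of $\rho$, the field $E$ is unramified outside $\Sigma$. The standard bound for the different gives
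$$\log|\mathrm{disc}\,E|\le n_E\sum_{\ell\in\Sigma}(\log\ell+\log n_E)=O(D^3\log p).$$
Under GRH, the number of primes of $E$ of norm at most $z$ is
$$\mathrm{Li}(z)+O\bigl(\sqrt z\,(\log|\mathrm{disc}\,E|+n_E\log z)\bigr);$$
see \cite[Th\'eor\`eme 4]{SerreCh}. Among these, $O(D^2)$ lie above $\Sigma$, and $O(D\sqrt z)$ have residue degree greater than one. Take $z=(2D\log p)^{\gamma_2}$ with $\gamma_2$ a sufficiently large constant. Then $E$ has a prime of degree one and norm at most $z$ which does not lie above $\Sigma$.

Consequently some conjugate of $\rho$ is fixed by $G_{K_{\mathfrak l}}$, for a prime $\mathfrak l$ of $K$ of norm at most $z$ not lying above $\Sigma$. There are $O(z)$ such primes. By \eqref{e:all} and Proposition \ref{p:count}, each accounts for at most $z^{\gamma_0}$ orbits. So there are $O(Dz^{\gamma_0+1})$ representations of degree at most $D$.
\end{proof}

To pass to simple groups we use the following observation. Write $\dim X$ for the dimension of a simple algebraic group of type $X$.

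\begin{lem}\label{l:field}
A simple group $G$ of type $X$ over $\F_{p^f}$ has a faithful irreducible representation over $\overline\F_p$ of some dimension $n\le\dim X$. If this representation has $j$ conjugates under $\Gal(\overline\F_p/\F_p)$, then $f\le jn^2$.
\end{lem}

\begin{proof}
The group $G$ acts faithfully on the Lie algebra of the adjoint algebraic group. Since $G$ is not a $p$-group, some composition factor is nontrivial, and hence faithful. Its traces lie in $\F_{p^j}$, so it can be realized over $\F_{p^j}$. Thus $p^f\le|G|\le p^{jn^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:three} and Corollary \ref{c:triangle}]
Let $U=\PP^1_\Q\setminus\{0,1,\infty\}$, and let $G$ be a simple group of type $X$ over $\F_{p^f}$. Let $\phi:\pi_1(U_{\overline\Q})\to G$ be an epimorphism of degree at most $D$. Composing with the representation of Lemma \ref{l:field} gives $\rho\in\Irr_n(U,p)$ with $\deg\rho\le D$ and $\ker\rho=\ker\phi$. Summing the bound of Theorem \ref{t:main}(i) over $n\le\dim X$ bounds the number of kernels.

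The action of $\Gal(\overline\F_p/\F_p)$ on $\Irr_n(U,p)$ commutes with that of $G_\Q$, so it preserves degrees. Theorem \ref{t:main} therefore bounds the number $j$ of Lemma \ref{l:field}, and with it $f$. This proves the corollary.

In the situation of Theorem \ref{t:three}, after extending $K$ by degree at most $6$ and changing the coordinate, we may assume that the branch points are $0,1,\infty$. The regular extension then gives an epimorphism $\phi$ of degree at most $6D$. The stated bounds follow on enlarging $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:many}]
Let $U\subset\PP^1_\Q$ be the complement of the branch locus, and define $\rho\in\Irr_n(U,p)$ as above. It is fixed by $G_\Q$, and so are its $j$ conjugates under $\Gal(\overline\F_p/\F_p)$. Suppose that $\ell\ne p$, that $\ell>(\dim X)!+1$, and that the branch points remain distinct modulo the primes above $\ell$. Their closure in $\PP^1_{\Z_\ell}$ is then \'etale, so it defines a marked curve of type $(0,m)$. Corollary \ref{c:good} and Proposition \ref{p:count} give $j\le\ell^{\gamma_0(n,0,m)}$. By Lemma \ref{l:field}, $f\le\ell^\gamma$ for a suitable $\gamma=\gamma(X,m)$, which we may take larger than $(\dim X)!+1$.
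\end{proof}

\begin{rmk}
The assumption that $p$ is odd enters only through Theorem \ref{t:dj}. We have not proved that $f$ is bounded over all branch loci of a given size $m\ge4$. Theorem \ref{t:many} shows that a sequence of examples with $f\to\infty$ would have to degenerate at a growing range of primes.
\end{rmk}

\end{document}
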